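\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[text={5.8in,8.4in},centering]{geometry}
\usepackage{hyperref,parskip}
\numberwithin{equation}{section}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\e}{\varepsilon}
\newcommand{\pe}{\mathrel{{+}{=}}}
\newcommand{\Zero}{\mathsf{Zero}}
\newcommand{\Guess}{\mathsf{Guess}}
\newcommand{\Test}{\mathsf{Test}}

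\title[Undecidability of uniform contraction]{Undecidability of uniform exponential contraction for viscous Hamilton-Jacobi equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Solutions of the periodically kicked viscous Hamilton-Jacobi equation on a torus approach one another at exponential rates $\lambda_1(\nu)\le\lambda_2(\nu)\le\cdots$ which depend on the viscosity $\nu$. Hyperbolicity of a periodic action-minimizing orbit can keep all but finitely many of these rates away from zero as $\nu\to0$.

We prove that no algorithm decides whether this happens, even when the answer is stable under perturbation. In a fixed large dimension, each Turing machine is assigned a computable open ball of smooth kick potentials. If the machine halts, every potential in the ball has a hyperbolic periodic minimizer and only finitely many slow modes. If it does not halt, no potential in the ball has a periodic minimizer, and every $\lambda_j(\nu)$ tends to zero. The proof constructs a variational problem whose minimizers correct the errors in their own Lagrangian and simulate a larger problem of the same kind on a smaller scale.
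\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a function on $\T^D$, let $b\in\R^D$ and $\nu>0$. The subject of this paper is the kicked equation
\begin{equation}\label{eq:HJ}
\varphi_t+b\cdot\nabla\varphi+\tfrac12|\nabla\varphi|^2=\nu\Delta\varphi+\sum_{j\in\Z}F(X)\delta(t-j),\qquad X\in\T^D .
\end{equation}
The field $b+\nabla\varphi$ solves the forced Burgers equation with mean velocity $b$. In one period, $f=e^{-\varphi/2\nu}$ evolves by the compact operator
\[
\cL_\nu f(Y)=(4\pi\nu)^{-D/2}\int_{\R^D}e^{-h(X,Y)/2\nu}f(X)\,dX,\qquad h(X,Y)=\tfrac12|Y-X-b|^2+F(X).
\]
List its eigenvalues as $z_0>|z_1|\ge|z_2|\ge\cdots$. The numbers $\lambda_j(\nu)=\log(z_0/|z_j|)$ are the rates at which solutions of \eqref{eq:HJ} converge to each other modulo constants.

These rates are positive for each $\nu>0$ (\cite{Si}). At $\nu=0$, exponential convergence comes from hyperbolicity of the orbits minimizing the action $\sum h(X_n,X_{n+1})$ (\cite{EKMS}, \cite{IS}). Khanin, Zhang and Zhang (\cite{KZZ}) joined the two mechanisms. They showed that $\liminf_{\nu\to0}\lambda_1(\nu)>0$ when $b=0$ and $F$ has a unique, non-degenerate minimum. The minimizer is then a hyperbolic fixed point.

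For $b\ne0$ the minimizer moves, and an orbit of period $q$ produces $q-1$ slow modes. Accordingly, we say that \eqref{eq:HJ} \emph{contracts uniformly up to finitely many modes} if $\liminf_{\nu\to0}\lambda_j(\nu)>0$ for some $j$. Ma\~n\'e's conjecture (\cite{Ma}) predicts that a generic potential has a hyperbolic periodic minimizer, and so suggests that this behavior is generic. After the work in \cite{FR}, \cite{CFR} and \cite{Co}, the $C^2$ form of the conjecture is established in the recent preprint \cite{C2a}; see \cite{C2b} for twist maps. Massart (\cite{Mas}) suggested that it should fail in finer topologies.

We show that for smooth potentials the alternative between periodic and non-periodic minimizers contains the halting problem, and that it does so on open sets.

\subsection*{Statement of the main result}

Periodic minimizers are defined in Section~\ref{sec:viscous}. Turing machines are identified with their numbers and are run on the empty tape.

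\begin{thmx}\label{thm:main}
There are integers $D,r_0$, a vector $b\in\Q^D$, and an algorithm which assigns to each Turing machine $\sM$ a trigonometric polynomial $F_\sM$ with rational coefficients and a rational $\rho_\sM>0$, such that the following holds whenever $\|F-F_\sM\|_{C^{r_0}}<\rho_\sM$.
\begin{enumerate}[(1)]
\item If $\sM$ halts, there is a unique periodic minimizer, and it is hyperbolic. Moreover $\lambda_j(\nu)\ge\frac12\log j-C$ for all $j\ge1$ and $0<\nu\le1$, where $C$ depends on $F$.
\item If $\sM$ does not halt, there is no periodic minimizer, and $\lambda_j(\nu)\to0$ as $\nu\to0$ for every $j$.
\end{enumerate}
\end{thmx}

Thus no algorithm decides whether \eqref{eq:HJ} contracts uniformly up to finitely many modes, or whether it has a periodic minimizer. This remains so if the algorithm is also given a ball of potentials on which the answer is constant. Any one machine that does not halt gives a counterexample to the smooth form of Ma\~n\'e's conjecture for twist maps. Our $D$ and $r_0$ are very large. We make no claim about low dimensions, or about deciding the behavior of $\lambda_1$ alone.

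\subsection*{Discussion of the result and the method}

Theorem~\ref{thm:main} is a counterpart, in the vanishing viscosity limit, of the undecidability of the spectral gap of quantum lattice systems in the thermodynamic limit (\cite{CPW}). Turing machines have been embedded in smooth dynamics in \cite{Mo1}, \cite{Tao} and \cite{CMPP}. There the tape is written in the digits of a coordinate, and a perturbation destroys it. Moore (\cite{Mo2}) conjectured that universal computation in finite dimension is never stable. Stable non-periodic optimization is known for certain fixed subshifts (\cite{HJXZ}). In our problem the perturbation changes the dynamics as well as the cost, and its size is fixed before the length of the computation is known.

The proof has four steps.
\begin{enumerate}
\item[Step 1.] We replace the action by a \emph{network}, a finite graph whose edges carry slightly wrong copies of a few elementary generating functions.
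\item[Step 2.] We find words in these elementary pieces in which the unknown errors cancel to high order. The difficulty is that neither an error nor a free flight can be run backwards.
\item[Step 3.] With these words we write a program. A path of small cost has to execute it, and its first return is an edge of a new network on a smaller scale. The graph of the new network is computed by the program, and its errors are half as large.
\item[Step 4.] Successive networks follow $\sM$ for more and more steps. If $\sM$ halts, the last graph is a single cycle. If it does not, the period of a minimizer could be halved indefinitely.
\end{enumerate}
Hierarchical self-simulation is due to G\'acs (\cite{Ga}). Its use to force aperiodicity and to carry a growing computation comes from the fixed point tilings of Durand, Romashchenko and Shen (\cite{DRS}). Step 2 is related to composite pulses (\cite{BHC}) and to the Solovay-Kitaev method without inverses (\cite{BG}).

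\subsection*{Plan of the paper}
\begin{itemize}
\item Section~\ref{sec:viscous} derives Theorem~\ref{thm:main} from a statement about the action.
\item Section~\ref{sec:networks} defines networks and states the renormalization step, Proposition~\ref{prop:renorm}. Section~\ref{sec:kick} realizes networks by kick potentials.
\item Sections~\ref{sec:program} and \ref{sec:renorm} prove Proposition~\ref{prop:renorm}, assuming Proposition~\ref{prop:gates}, which expresses Step 2.
\item Proposition~\ref{prop:gates} is proved in Sections~\ref{sec:cancel} and \ref{sec:gates}.
\end{itemize}

\section{The viscous equation and periodic configurations}\label{sec:viscous}

A \emph{$t$-periodic configuration} is a sequence $X_n\in\R^D$ for which $X_{n+t}-X_n$ is a constant integer vector. Its action is $\sum_{0\le n<t}h(X_n,X_{n+1})$. Let $m$ be the infimum of the action divided by $t$, over all periodic configurations. The \emph{excess} is the action minus $mt$. A \emph{periodic minimizer} is a configuration of excess zero. It defines a periodic orbit of the twist map generated by $h$ on $\T^D\times\R^D$, and we identify it with that orbit.

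\begin{theorem}\label{thm:action}
The objects in Theorem~\ref{thm:main} can be chosen so that, for $\|F-F_\sM\|_{C^{r_0}}<\rho_\sM$:
\begin{enumerate}[(1)]
\item If $\sM$ halts, there is a unique periodic minimizer. It is hyperbolic, and it has a period which does not depend on $F$.
\item Otherwise, every $t$-periodic configuration has excess at least $e^{-C\log^2(t+1)}$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Subtract a constant so that $m=0$. By weak KAM theory (see \cite{GT}), there is a continuous periodic $\psi$ with $h(X,Y)+\psi(X)-\psi(Y)\ge0$, and a bi-infinite orbit along which equality holds. In the tube of radius $\sqrt\nu$ around this orbit the linear terms of the action telescope, and the remainder is $O(\nu)$ per step. Integrating over the tube gives $z_0\ge c>0$.

Suppose that $h(X,Y)+\psi(X)-\psi(Y)\ge g(X,Y)$, with $g$ continuous on $\T^D\times\T^D$. As in \cite{KZZ}, conjugate $\cL_\nu$ by $e^{\psi/2\nu}$. The resulting kernel on the torus is at most $C\nu^{-D/2}e^{-g/2\nu}$. Weyl's inequality for the Hilbert-Schmidt norm gives, with $w_j=z_j/z_0$,
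\begin{equation}\label{eq:HS}
\sum_j|w_j|^2\le C\nu^{-D}\iint e^{-g/\nu}.
\end{equation}

(1) Let $O$ be the minimizer, and let $\chi$ be smooth and comparable to the squared distance to its projection. For small $c>0$, the periodic minimizer of $F-2c\chi$ has the same period. By compactness and uniqueness it tends to $O$ as $c\to0$. Since $O$ is non-degenerate and is an orbit for both potentials, the two minimizers coincide for small $c$. Take $\psi$ for $F-2c\chi$ and subtract $c\chi$ from it. Then \eqref{eq:HS} holds with $g=c\chi(X)+c\chi(Y)$, and its right side is bounded. Hence $j|w_j|^2\le C$.

(2) Suppose that $\lambda_J(\nu)\ge c$ along a sequence $\nu\to0$. Let $t_0=\lceil K\log(1/\nu)\rceil$ and $t_0<t\le t_0+J$. The trace of $\cL_\nu^t$ is an integral over $t$-periodic configurations, each of action at least $\nu^{1/2}$. Therefore
\[
\Big|\sum_jw_j^t\Big|\le(C\nu^{-D/2})^te^{-\nu^{-1/2}/4}\le\nu .
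\]
For large $K$, \eqref{eq:HS} with $g=0$ gives $\sum_{j\ge J}|w_j|^t\le\nu$. Tur\'an's second main theorem (\cite{Tu}) states that complex numbers $w_0,\dots,w_{J-1}$ of largest modulus $1$ satisfy
\[
\max_{t_0<t\le t_0+J}\Big|\sum_{j<J}w_j^t\Big|\ge\Big(\frac{J}{8e(t_0+J)}\Big)^J .
\]
The right side exceeds $2\nu$ for small $\nu$, which is a contradiction.
\end{proof}

\section{Networks and their minimizers}\label{sec:networks}

We fix integers $d,B,C_1,C_2,k_0,1/\beta,n,r,k$ in this order, each large in terms of the preceding ones. Here $d$ is even, $n+2$ is a power of $2$, and $B/\beta\le n\le3B/\beta$. For a large integer $\ell$ put
\[
\e=2^{-\ell},\quad \delta=2^{-\lfloor\beta\ell\rfloor},\quad u=\delta^{C_2},\quad P=\delta^{-1},\quad R=u^{-2/k_0},\quad \e_*=\e^{B/3}.
\]
We write $A\lesssim A'$ if $|A|\le\e^{-o(1)}A'$ as $\ell\to\infty$, uniformly in all other data. In expressions $\delta^{-C}$ the exponent does not depend on $\beta$, so $\delta^{-C}\le\e^{-1/100}$.

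\subsection{Letters}
The \emph{point letters} are the following maps of $\R^d$:
\[
x_1\pe\pm1,\qquad x_i\pe\pm x_j/2\quad(i\ne j),\qquad x_1\pe\pm x_2x_3 .
\]
There are also two \emph{kicks}, with potentials $\pm x_1$, and the \emph{free flight} $T$. A letter $a$ has a map $\gamma_a$, which is the identity for kicks and for $T$. It has a potential $W_a$, which is zero except for kicks. Its \emph{nominal} step and cost are
\[
x'=\gamma_a(x)+se_1,\qquad W_a(x)+s^2/2,
\]
where $s$ is arbitrary if $a=T$, and $s=0$ otherwise. The corresponding symplectic map $\hat a$ of $\R^{2d}$ is the cotangent lift of $\gamma_a$, or $p\pe\nabla W_a$, or $x_1\pe p_1$. Every letter except $T$ has an inverse letter. Words are read from left to right.

If $f$ does not depend on $x_i,x_j$, the commutator of $x_i\pe sx_j$ and $x_j\pe f$ is $x_i\pe\pm sf$. The same holds when $s$ is a function of the other variables. Such commutators give words for all integer translations, for the group $SL_d(\Z[1/2])$, and for shears and kicks by any monomial in at most three variables.

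\subsection{Networks}
A \emph{diagram} $\cG$ is a finite directed graph whose vertices, called \emph{sites}, are points of $\Z^4$, and whose edges $(a,z,z')$ are labelled by letters.

An \emph{$\e$-network} over $\cG$ is a directed multigraph with the same vertices. It contains the edges of $\cG$, which are called \emph{legal} and have length $1$. It may also contain countably many \emph{illegal} edges of positive lengths. For every bi-infinite path $\omega$ there is a cost $h_\omega:\R^d\times\R^d\to\R\cup\{\infty\}$, attached to the edge $\omega_0$. If $\omega_0$ is illegal, then $h_\omega\ge P(1+\text{length})$. If $\omega_0=(a,z,z')$ is legal, we require the following.
\begin{enumerate}[({N}1)]
\item $h_\omega$ is lower semicontinuous and is infinite off a compact set. If $h_\omega(x,x')<P$, then $|x|\le R$, $|x'-\gamma_a(x)-se_1|\le\e$ and $h_\omega(x,x')\ge W_a(x)+s^2/2-\e$ for some $s$, with $s=0$ unless $a=T$.
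\item On the ball of radius $\ell$ in $\R^{2d}$ there is a symplectic map $\Phi_\omega(x,p)=(x',p')$ with $\|\Phi_\omega-\hat a\|_{C^r}\le\e$. It has an \emph{action} $A_\omega$, with $dA_\omega=p'dx'-p\,dx$ and $|A_\omega(0)|\le\e$, such that $h_\omega(x,x')\le A_\omega(x,p)$.
\item At each point where $h_\omega<P$, it has a supergradient $(-p,p')$ with this property: if $|(x,p)|<\ell$, then $\Phi_\omega(x,p)=(x',p')$ and $h_\omega(x,x')=A_\omega(x,p)$.
\item For each letter there is a polynomial map $\cP_a(z,z',x,p)$, of degree at most $k$ and with coefficients at most $\e$, such that $|\Phi_\omega-\hat a-\cP_a|\le\e^B$.
\item If two paths agree on $[-j,j]$, their maps and actions differ by at most $e^{-(j+1)/\e}$.
\end{enumerate}

A \emph{cycle} is a closed path together with a periodic sequence of points of $\R^d$. Its cost is the sum of the costs of its steps. Excess and minimizing cycles are defined as in Section~\ref{sec:viscous}, with total length in place of $t$. A minimizing cycle is \emph{regular} if its steps cost less than $P$ and, with the momenta from (N3), it is an orbit of the maps $\Phi_\omega$.

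\begin{lemma}\label{lem:orbit}
Suppose that $x_0,\dots,x_{t-1}$ minimize $\psi(x_0)$ plus the cost along a path, for fixed $x_t$. Assume that $\psi$ is differentiable at $x_0$ and that each step costs less than $P$. Then the sequence is the orbit of $(x_0,\nabla\psi(x_0))$ and its cost is its action, provided that this orbit stays in the ball of radius $\ell$.
\end{lemma}
\begin{proof}
If a sum of two functions has a minimum at a point where both have supergradients, these are unique and opposite. Apply (N3) at each step in turn.
\end{proof}

\begin{lemma}\label{lem:crude}
Consider a word of bounded length whose subwords act on $x$, and on the displacements $s$, by polynomials of degree at most $\Delta$. Suppose that a configuration along it costs less than $P/2$. Then it is within $O(\e R^{2\Delta})$ of the nominal configuration with the same initial point and displacements, and its cost is at least the nominal cost minus $O(\e R^{2\Delta})$.
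\end{lemma}
\begin{proof}
Each step costs at least $-2R$, so each costs less than $P$. Use (N1), and carry the error of each step through the rest of the word.
\end{proof}

The \emph{terminal diagram} is a single cycle. It is labelled by three repetitions of a word with nominal cost $|x|^2+\frac12|x'-x|^2$.

\begin{lemma}\label{lem:terminal}
A network over the terminal diagram has a unique minimizing cycle. It makes one turn, is regular, and is hyperbolic.
\end{lemma}
\begin{proof}
The nominal cost of a turn is a positive definite quadratic form. Its map is linear and hyperbolic, and the unstable space is the graph of the gradient of a positive definite form. Take the periodic legal $\omega$, and let $H$ be the least cost of a turn with given endpoints. The true map has a hyperbolic fixed point near $0$, of action $c=o(1)$. Over a large fixed ball, its local unstable manifold is the graph of $\nabla\psi$, with $\psi$ close to that form. Let $\bar\psi=\min(\psi,1)$ on this ball and $\bar\psi=1$ elsewhere. We claim that
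\[
\bar\psi(x)+H(x,x')\ge\bar\psi(x')+c .
\]
Minimize the left side for fixed $x'$. If the minimum is at most $1+c$, then $\psi(x)<1$ by Lemma~\ref{lem:crude}. By Lemma~\ref{lem:orbit}, the minimizer is an orbit on the unstable manifold and the minimum is $\psi(x')+c$. This proves the claim. It also shows that the only legal cycle with mean cost $c$ per turn is the fixed point.

For a turn at distance $j$ from the nearest illegal edge, the same proof and (N5) give the claim with error $Ce^{-(j+1)/\e}$. Incomplete turns cost at least $-CR$. An illegal edge costs more than these losses, so no cycle containing one is minimizing.
\end{proof}

The next proposition is proved in Sections~\ref{sec:program} and \ref{sec:renorm}.

\begin{proposition}\label{prop:renorm}
There are $\ell_*$ and an algorithm which assigns to $\sM$ and $\ell\ge\max(\ell_*,\sM)$ a diagram $\cG_\ell$. It is strongly connected, has no multiple edges, has out-degrees at most $3$, and its closed paths have lengths divisible by $3$. If $\sM$ halts within $\log\ell$ steps, $\cG_\ell$ is the terminal diagram. Otherwise, each $\e$-network $\cN$ over $\cG_\ell$ gives an $\e/2$-network $\cN'$ over $\cG_{\ell+1}$ with the following properties.
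\begin{enumerate}[(1)]
\item A cycle of $\cN$ either has excess at least $\e$, or induces a cycle of $\cN'$ with at most half as many edges and at most $\e^{-C}$ times the excess.
\item A regular minimizing cycle of $\cN'$ is induced by exactly one minimizing cycle of $\cN$. The latter is regular, and the return maps of the two are $C^1$ conjugate. The ratio of their lengths depends only on $\sM$ and $\ell$.
\end{enumerate}
\end{proposition}

\begin{corollary}\label{cor:network}
The two alternatives of Theorem~\ref{thm:action} hold for the cycles of any $\e$-network over $\cG_\ell$, with $t$ the number of edges.
\end{corollary}
\begin{proof}
If $\sM$ halts, apply the proposition until the terminal diagram appears, and use Lemma~\ref{lem:terminal}. Otherwise, a cycle with $t$ edges meets the first case of (1) after $j\le\log_2t$ applications. Its excess is then at least $2^{-C(\ell+j)^2}$.
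\end{proof}

\section{Realization by a kick potential}\label{sec:kick}

Fix $\sM$ and $\ell=\max(\ell_*,\sM)$. To an edge $e$ of $\cG_\ell$ with letter $a$ attach the polynomial
\[
h_e(x,x')=W_a(x)+\tfrac12\langle K_a^{-1}v,v\rangle+(|x|^2/\ell^4)^{1/\e},\qquad v=x'-\gamma_a(x).
\]
Here $K_a=\e^4I$, except that $K_T=\e^4I+e_1e_1^{\mathsf T}$. Restricted to $|x|,|x'|\le R^3$, these costs form an $\e$-network. So does any sufficiently $C^{r+1}$-small perturbation satisfying (N5).

Number the sites. Fix a site $i$, and interpolate $h_e$ in the number $j$ of the end of $e$. Add $J\prod(j-j')^2$, where $j'$ runs over the successors of $i$ and $J$ is large. We get a function $h_{ij}(x,x')$, which equals $h_e$ on edges and is as large as we wish on non-edges. It has degree at most $6$ in $j$ and at most $2$ in $x'$. Hence $h_{ij}=-\langle U_i(x),V_j(x')\rangle$, where $V_j(x')$ is the vector of all such monomials. Its dimension $d'$ does not depend on $\sM$.

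Put $D=1+3d'$, $b=(1/3,0)$ and $r_0=r+7$. The sites fall into layers indexed by $\Z/3$, and each edge leads to the next layer. For a site $i$ in layer $s$, embed the ball $|x|\le2R^3$ in $\T^D$ as follows. The first coordinate is $s/3$. Of the three remaining blocks, block $s$ is $\sigma U_i(x)$, block $s-1$ is $\sigma V_i(x)$, and block $s+1$ is zero. Here $\sigma>0$ is small. These \emph{sheets} are disjoint.

Write $X_\perp$ for the three blocks. Let $F_0=F_1+\Lambda_0G$, where $F_1=-|X_\perp|^2$ near the sheets. The smooth function $G\ge0$ vanishes exactly on the sheets, and over them it is the squared normal coordinate. Between sheets in consecutive layers,
\[
h(X,Y)=\sigma^2h_{ij}(x,x')+\tfrac12|Y_\perp|^2-\tfrac12|X_\perp|^2 .
\]
Write the normal coordinate as $\sigma\Lambda_0^{-1/2}\eta$. Along a path $\omega$ of $\cG_\ell$, the action divided by $\sigma^2$ is, up to a telescoping term,
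\begin{equation}\label{eq:full}
\sum_n\cH_n,\qquad \cH_n=h_{\omega_n}(x_n,x_{n+1})+|\eta_n|^2+f_{\omega_n}(x_n,\eta_n,x_{n+1},\eta_{n+1}).
\end{equation}
For bounded $\eta$, the functions $f_e$ tend to zero in $C^{r+7}$ as $\Lambda_0\to\infty$ and $F-F_0\to0$.

\begin{lemma}\label{lem:center}
If the $f_e$ are small enough, there is an $\e$-network over $\cG_\ell$, without illegal edges and with costs close to the $h_e$, with the following properties. Its critical cycles with $|x_n|\le2R$ lift to periodic critical points of \eqref{eq:full} with the same action. Every periodic critical point with $|x_n|\le R$ and $\eta_n$ in a prescribed bounded set is such a lift. Hyperbolic cycles lift to hyperbolic orbits.
\end{lemma}
\begin{proof}
Put $w_n=(x_n,p_n)$, with $p_n=-\partial_{x_n}\cH_n$. The equations for a critical point take the form
\[
w_{n+1}=\Phi_{\omega_n}(w_n)+g_n(w_n,\eta_n,\eta_{n+1}),\qquad \eta_n=g_n'(w_n,\eta_{n-1},\eta_n,\eta_{n+1}).
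\]
Here $\Phi_e$ is generated by $h_e$, and $g_n,g_n'$ are small in $C^{r+6}$. Cut off $g_n,g_n'$ outside a large ball. The map $\Phi_e$ is a product of three Hamiltonian time-one maps, and we cut off their Hamiltonians too.

We use the Lyapunov-Perron construction of a center manifold (\cite{Va}). Given $\omega$, $w_0$ and $(\eta_n)$, the first equation determines $(w_n)$. The second is then a contraction in the norm $\sup\mu^{-|n|}|\eta_n|$. This holds for all $\mu$ in any prescribed compact interval beyond the Lipschitz constants of the $\Phi_e^{\pm1}$, once the $f_e$ are small. We obtain $\eta_0=\eta_\omega(w_0)$ and $w_1=\Phi_\omega(w_0)$, which are $C^{r+5}$-close to $0$ and to $\Phi_{\omega_0}$. Every bounded solution lies on these graphs. Likewise, every bounded solution of the linearized equations is tangent to them, which gives the last assertion.

If two paths agree on $[-j,j]$, the contraction estimate bounds the difference of their graphs by $C\mu^{-j}$. By interpolation it is at most $C\mu^{-j/(r+5)}$ in $C^{r+4}$. We take $\mu$ large.

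On the graph let $\alpha_\omega=p_0\,dx_0+\partial_{\eta_0}\cH_{-1}\,d\eta_0$. Where there is no cutoff, $\Phi_\omega^*\alpha_{\omega'}-\alpha_\omega=d\cH_0$, with $\omega'$ the shifted path. Moser's argument gives coordinates close to the identity in which $\alpha_\omega$ is $p\,dx$ plus the differential of a small function. In these coordinates $\Phi_\omega$ has a generating function $h_\omega$ close to $h_{\omega_0}$. Along orbits it differs from $\cH_0$ by a telescoping term. These operations preserve the exponential dependence on $\omega$, so (N5) holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:action}]
Let $m'$ be $\sigma^2$ times the least mean cost of this network. Over any closed path, a cycle of least cost has $|x_n|\le R$. Indeed, if the largest $|x_n|$ exceeded $R$, replacing that point by $0$ would lower the cost. So this cycle is critical and lifts, and $m\le m'$.

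Now take a $t$-periodic configuration of least action. Moving one point to a sheet shows that $\Lambda_0G(X_n)\le C$ for all $n$. Call a step \emph{bad} if it does not follow an edge with $Y-X-b$ small. Since $\cG_\ell$ is strongly connected, a bad step can be replaced by a path of edges through the centers of the sheets. If $J$ is large and $\sigma$ is then small, each replacement lowers the action minus $m'$ times the period by at least $\sigma^2$.

After these replacements, minimize the action over configurations near the same sequence of sheets. The two one-point comparisons above show that the minimizer is a critical point with $|x_n|\le R$ and $\eta_n$ bounded. By Lemma~\ref{lem:center} its mean action is at least $m'$. It follows that $m=m'$. Also, a $t$-periodic configuration of least action either has excess at least $\sigma^2$ or is the lift of a cycle. Corollary~\ref{cor:network} gives both alternatives.

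The numbers $J,\sigma,\Lambda_0$ and the permitted size of $F-F_0$ are subject to finitely many inequalities. These involve only bounds on the derivatives of explicit polynomials and cutoffs, so the numbers can be computed from $\cG_\ell$. We take for $F_\sM$ a rational approximation of a sufficiently long Fourier sum of $F_0$.
\end{proof}

\section{The program}\label{sec:program}

\subsection{Gates}
A \emph{program} is a finite directed multigraph whose edges, called \emph{gates}, carry maps $\gamma_g$ of the following kinds:
\begin{enumerate}[(G1)]
\item $x_i\pe\pm Nx^\alpha$, where $1\le|\alpha|\le3$ and $\alpha_i=0$;
\item $x_i\pe\rho x_j$ or $x_i\pe\rho$, where $|\rho|\le\delta^{C_1}$ is rational, with $O(\ell)$ digits.
\end{enumerate}
There is also one \emph{kick gate}, with $\gamma_g$ the identity, which will carry a potential $\kappa x_i$. One path of linear gates, whose product is the identity, is marked as the \emph{bottleneck}. For a gate $g$ on it, let $L_g$ be the product of the preceding gates on it.

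\begin{proposition}\label{prop:gates}
There is an integer $N\ge2$ for which the following holds. In a program with $\ell^{O(1)}$ gates, each gate can be replaced by a path of letters, of length divisible by $3$, so as to form a diagram with sites of size $\ell^{O(1)}$. This diagram is computable from the program in work space $(\log\ell)^{O(1)}$.

In any $\e$-network over it, one can change coordinates and add a telescoping term at the vertices of the program, both by amounts $\lesssim\e$, with the following result. Let $H_g$ be the least cost along $g$ with given endpoints, let $\Phi_g$ be its map, and put $v=\gamma_g^{-1}(x')-x$. There are numbers $c_g\lesssim\e$ and $\kappa_g$, and symmetric matrices $C^{-1}\le Q_g\le C$, all independent of $\omega$. Here $\kappa_g=\kappa$ for the kick gate and $\kappa_g=0$ otherwise, and:
\begin{enumerate}[(1)]
\item For all $x,x'$,
\[
H_g-c_g\ge\kappa_gx_i\mathbf 1_{|x|\le1}+c\min(1,|x|^{n+2}+|v|^2)-C\kappa_g^2-\e_* .
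\]
\item On the bottleneck, if $|x|,|x'|\le\e^9$, then $H_g-c_g\ge(\frac12-\e^8)\langle Q_g^{-1}v,v\rangle-\e_*$.
\item $\Phi_g$ is bounded in $C^r$ near $0$. For $|x|,|p|\le\delta$, the map $\hat\gamma_g^{-1}\Phi_g$ sends $(x,p)$ to
\[
\big(x+Q_gp+O((|x|+|p|)|p|+|\kappa_g|+\e_*),\ \ p+\kappa_ge_i+O(|p|^2+\kappa_g^2+\e_*)\big).
\]
The action is $c_g+\kappa_gx_i+O(|p|^2+\kappa_g^2+\e_*)$.
\item Let $\tau=\sum\langle Q_gl_g,l_g\rangle$, summed over the bottleneck, where $l_g$ is the second row of $L_g^{-1}$. If $\tau\ge1/\e$, then $\kappa\tau=\e^{60}(1+O(\e^{3/2}))$.
\end{enumerate}
\end{proposition}

The constants $c_g$ are unknown, and they are far larger than the costs of the next network. The program must therefore use each gate the same number of times, whatever it does.

\subsection{Operations}
Put $\zeta=\e^{40}$, $\Lambda=\e^{-30}$ and $y=x/\zeta$. Repeated commutators give $x_i\pe\pm N^{2^t}x_j$ with $4^t$ gates. Choose $t$ so that this coefficient is between $\delta^{-C_1}$ and $\delta^{-2C_1}$. A commutator with (G2), and one more with (G1), give $x_i\pe sx^\alpha$ for $|s|\le1$.

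In particular, we can double one coordinate and halve another. A \emph{squeeze} multiplies $x_i$ by a power of $2$ between $\e^{200}$ and $\e^{-200}$. It spreads the reciprocal factor over twenty spare coordinates. By contracting $x_i$ beforehand and expanding it afterwards, we get $y_i\pe sy^\alpha$ for $|s|\le\e^{-100}$ and $1\le|\alpha|\le3$. Each of these operations takes $\ell^{O(1)}$ gates.

In the coordinates $y$, the initial pieces of an operation and their inverses are polynomial maps. Their degrees are bounded by a numerical constant, and their coefficients by a numerical power of $1/\e$. These bounds do not depend on $d$.

A coordinate \emph{holds} the integer $j$ if $y_i$ is $jU$ plus a small \emph{offset}. For \emph{data} the unit $U$ is $\Lambda$, and for \emph{counters} it is $u/\zeta$. The number of integers held at any time is bounded by a numerical constant. The other coordinates serve as spares. While a coordinate is a counter it takes no part in operations on data. Operations on counters are affine, and their initial pieces have linear parts and inverses of norm at most $\delta^{-C}$. Let $M=2^{\lfloor\sqrt\ell\rfloor}$. We use three subroutines.

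$\Zero(i)$ multiplies $x_i$ by $u/\zeta$ (data) or by $128/u$ (counter), and undoes this. It can be passed with $|x|<1$ only if $|y_i|<1/u$, respectively $|x_i|<u/128$.

$\Guess(i)$ applies $\Zero$ to two fresh counters and reaches a vertex with two loops. The first loop adds $U/2$ to $y_i$ and $1$ to the first counter. The second changes the signs of $y_i$ and of a spare, and adds $1$ to the second counter. The exit subtracts $M$ and $1$ from the counters, applies $\Zero$ to them, and changes the two signs again. So the loops are used $M$ times and once. Depending on their order, any integer in $[-M/2,M/2]$ is added to the content of $y_i$.

$\Test(f)$ is defined for an integer polynomial $f$ in the contents, of degree at most $2$ for data and $1$ for counters. It adds $U(f(y/U)-M/2-1)$ to a spare $y_i$ and runs $\Guess(i)$, $\Zero(i)$, $\Guess(i)$. It then subtracts the same quantity and runs $\Zero(i)$. It can be passed exactly when $1\le f\le M+1$, and it then changes nothing.

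To \emph{clear} $y_i$, run $\Guess(i)$ and $\Zero(i)$. To \emph{move} its content to $y_j$, run $\Guess(j)$, subtract $y_j$ from $y_i$, run $\Zero(i)$, add $y_j$ back, and clear $y_i$. None of these changes the offsets. In each case the only guesses that pass are polynomials in the contents.

\subsection{The simulation}
The program uses a deterministic counter machine number $\mathsf e$, with a fixed number of counters and with all states on paths from the initial to the final one. A branch of this machine is realized by $\Zero$ on one side and $\Test$ on the other. Each step also advances an extra counter, the \emph{clock}. The machine can increase a data integer $j$, and it can \emph{forbid} the current value of $j$.

Number the triples $(a,z,z')$ with $|z|_\infty,|z'|_\infty\le2^{\lfloor(\ell+1)^{1/4}\rfloor}$ by an injective affine function $\operatorname{code}$. The program consists of the following stages, and then returns to its starting vertex. Subroutines are separated by identity gates.
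\begin{enumerate}[1.]
\item Four fixed coordinates are meant to hold a site $z$. Apply the data version of $\Zero$ to all the others. Move the four contents, which forces them to be integers.
\item For each $i$, move any content away from $y_i$. Add $y_i^{k_0}$ to a spare, apply $\Zero$ to it, and subtract $y_i^{k_0}$. This uses a bounded word of shears with unit coefficients in $y$.
\item Guess a letter $a$ and a site $z'$, and test that $(a,z,z')$ is in range. Apply $\Zero$ to the counters of the machine, load $(\ell+1,\sM,\mathsf e)$, and run it. Whenever it forbids $j$, run $\Test((\operatorname{code}(a,z,z')-j)^2)$. Clear the counters and $j$.
\item For each point letter, move all contents away from its coordinates. Guess a bit in a coordinate $y_c$. Check by quadratic tests that the bit is $1$ if this letter is $a$, and $0$ otherwise. Apply the letter to $y$ with its coefficient multiplied by $y_c/\Lambda$, and clear $y_c$.
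\item Free $y_1$, and prepare bits $y_{c_\pm}$ for the two kicks in the same way. Multiply a spare $y_i$ by $\e^{10}$, and add $(y_{c_+}-y_{c_-})y_1/\Lambda$ to it. Pass the kick gate $\kappa x_i$. Undo the two operations and clear the bits.
\item Free $y_1,y_2$, and prepare a bit $y_c$ for $T$. Apply $y_1\pe\e^{-10}y_cy_2/\Lambda$, pass the bottleneck, undo the shear, and clear $y_c$. The bottleneck divides $y_2$ by a large number $\Gamma$ and multiplies it back. It uses enough spares that none is expanded by more than $\e^{-10}$.
\item Clear $a$ and $z$, and move $z'$ to the four site coordinates.
\end{enumerate}

There is a numerical constant $C_0$ with the following property. Outside the bottleneck, and for offsets up to $\delta^{-C}$, the maps in $y$ between any two places of a correct passage have first and second derivatives at most $\e^{-C_0}$. We take $\Gamma=\e^{-4C_0-100}$, and then choose $d$ large enough to supply the spares. In Proposition~\ref{prop:gates}(4) we have
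\begin{equation}\label{eq:tau}
c\Gamma^2\le\tau\le\delta^{-C}\Gamma^2,\qquad \kappa\tau=\zeta\e^{20}(1+O(\e^{3/2})).
\end{equation}
The rows of $L_g^{-1}$ other than the second have norm at most $\delta^{-C}$. Since $B$ is chosen after $\Gamma$, the terms $\e_*$ are negligible in the cost and $C^0$ estimates below. If the offsets are $\lesssim1$ and the guesses are correct, then $|x|\le\delta^2$ at every gate, by the choice of $C_2$.

\subsection{Self-reference}
Let $\cG(\ell,\sM,\mathsf e)$ be the terminal diagram if $\sM$ halts within $\log\ell$ steps, and the diagram of the above program otherwise. Writing it down does not require running machine $\mathsf e$. The gates are listed by counting and by recursions of depth $O(\log\ell)$. So for fixed $\mathsf e$ and for $\sM\le\ell$, this diagram is computable in space $(\log\ell)^{O(1)}$.

A Turing computation in space $s$ can be performed with a fixed number of counters, with values and running time $2^{O(s)}$ (\cite{FMR}). Hence there is a counter machine which, on input $(\ell,\sM,\mathsf e)$, forbids exactly the codes of the non-edges of $\cG(\ell,\sM,\mathsf e)$. Let $\mathsf e$ be the number of this machine, and put $\cG_\ell=\cG(\ell,\sM,\mathsf e)$. For large $\ell$, all sites are in range and all counters and tested values are below $M/2$. Stage 3 of the program of $\cG_\ell$ then admits exactly the edges of $\cG_{\ell+1}$. The properties of the graph stated in Proposition~\ref{prop:renorm} hold by construction.

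\section{The renormalization argument}\label{sec:renorm}

Let $\cN$ be a network over a non-terminal $\cG_\ell$, in the coordinates of Proposition~\ref{prop:gates}. A visit to the starting site is \emph{clean} if the two edges before it and the two after it are legal. A \emph{segment} is a path from one clean visit to the next.

A \emph{run} is a legal segment in which every $\Guess$ uses its loops $M$ times and once, and the counter machine follows its true computation. All runs use each gate equally often. They have a common length $t_*\lesssim1$, and the sum of their constants $c_g$ has a common value $c_*\lesssim\e$. Each edge of $\cG_{\ell+1}$ determines one run, in which all guesses are correct.

\begin{lemma}\label{lem:fault}
A configuration along a segment which is not a run costs at least $\e^{3/5}(1+\text{length})$. So does a cycle with no clean visit.
\end{lemma}
\begin{proof}
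A \emph{fault} is an illegal edge, or a gate passed with $|x|\ge1$ or $|v|\ge\e^{1/4}$. A faulty gate costs at least $c\e^{1/2}$. An illegal edge pays for the incomplete gates next to it, since these lose $\lesssim R$. Any other gate loses $\lesssim\e$.

Over $\delta^{-C}$ gates without a fault, a counter deviates from its nominal motion by at most $\delta^{-C}\e^{1/4}\ll u$. Each loop of a $\Guess$ advances a counter by $u$, each step of the machine advances the clock by $u$, and $|x|<1$. So a stretch with no fault and no clean visit has length at most $\delta^{-C}$, in whatever state it begins. This proves the bound when there is a fault, and shows that a cycle with no clean visit has one. In a segment with no fault, the tests on counters force the path to be a run.
\end{proof}

\begin{lemma}\label{lem:cost}
Suppose that a configuration along a run costs $c_*+\kappa\zeta E$, with $E<4P$. Then it is the run of an edge $(a,z,z')$ of $\cG_{\ell+1}$. Its endpoints hold $z$ and $z'$, and their offsets and $E$ satisfy the conclusions of (N1) for $\e/2$.
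\end{lemma}
\begin{proof}
By Proposition~\ref{prop:gates}(1), every gate has $|x|<1$ and $|v|^2\le C\kappa$. By \eqref{eq:tau}, $|v|/\zeta\le C\e^{-10}/\Gamma$. Hence, up to the bottleneck, $y$ follows its nominal motion within $\e^{50}$. All tests in these stages are passed, so the guesses are correct and $(a,z,z')$ is an edge. Stage 2 gives $|y_i|^{k_0}\le3/u$ for the initial offsets. Their norm is therefore at most $R$.

At the kick gate, $\kappa x_i=\kappa\zeta(W_a+O(\e^9))$, with $W_a$ evaluated at the initial offset. Using (1) again, we get $\sum|v|^2\le CP\kappa\zeta$.

Let $\Delta$ be a partial sum of $L_g^{-1}v_g/\zeta$ along the bottleneck. By \eqref{eq:tau}, $|\Delta_2|\le C\e^{10}\sqrt P$, and the other components are at most $\delta^{-C}/\Gamma$. Only data are held at this stage, so $|x|\le\e^9$ throughout. For the full sum, Proposition~\ref{prop:gates}(2) and the Cauchy-Schwarz inequality show that the bottleneck contributes to $E$ at least
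\[
(1-2\e^8)\frac{\zeta^2\Delta_2^2}{2\tau\kappa\zeta}-\e^2\ \ge\ \tfrac12(\e^{-10}\Delta_2)^2-\e^{4/3}.
\]
When the shear of stage 6 is undone, $y_1$ has moved by $s=-\e^{-10}\Delta_2$ if $a=T$. All other displacements are $O(\e^9)$. The remaining stages are again followed within $\e^{50}$.
\end{proof}

\begin{lemma}\label{lem:map}
Write the map of the run of $(a,z,z')$ in terms of the offsets and of $\tilde p=p/\kappa$. Subtract $c_*$ from its action and divide by $\kappa\zeta$. The resulting map and action satisfy the estimates in (N2) and (N4) for $\e/2$.
\end{lemma}
\begin{proof}
Let the \emph{ideal} map of a gate be $\hat\gamma_g$. On the bottleneck we precede it by $x\pe Q_gp$, and at the kick gate by $p\pe\kappa e_i$. Let $I_j$ be the ideal map of the first $j$ gates, as a function of the initial offset and $\tilde p$. By \eqref{eq:tau}, the ideal map of the whole run is $\hat a$ plus a polynomial map with coefficients $O(\e^{3/2})$, which depends only on $a$.

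The true map is this map composed with all the maps $\Psi_j=I_j^{-1}\Phi_{g_j}I_{j-1}$. We claim that $|\Psi_j-\mathrm{id}|\le\e^8$ on the ball of radius $4\ell$. Outside the bottleneck $|p|\le\kappa\e^{-2C_0}$, and the claim follows from Proposition~\ref{prop:gates}(3) and the choice of $\Gamma$. On the bottleneck, $|p|\le\delta^{-C}\kappa\Gamma\e^{-10}$. The errors $\e^9|p|$ in position and $|p|^2$ in momentum pull back to at most
\[
\delta^{-C}\e^{-10}\Gamma\,\e^9|p|/\zeta\le\delta^{-C}\e^9,\qquad \delta^{-C}\e^{-20}|p|^2/\kappa\le\delta^{-C}\e^{20}.
\]
This proves the claim. The bound on the action at $0$ also follows from (3).

Each $I_j$ is a polynomial map of bounded degree which sends that ball into the ball of radius $\delta$. So all its derivatives are $O(\delta)$. Replace $\Phi_g$ by its Taylor polynomial of degree $r-1$ at $0$. This changes $\Psi_j$ by at most $\e^{-C}\delta^r$ in $C^r$, with $C$ independent of $r$. By the choice of $r$, the change is below $\e^{2B}$. Thus $\Psi_j-\mathrm{id}\lesssim\e^8$ in $C^r$ as well, which gives (N2). By (N5) and interpolation, for the purpose of (N4) we may use one Taylor polynomial per gate, independent of $\omega$.

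Fix $a$. Every correct guess is a polynomial in $(z,z')$. So $I_j$ is a polynomial in the initial point, in $(z,z')$, and in the number of turns already made in the current $\Guess$. The claim remains true for real values of these parameters in the unit cube, because the content tested by each $\Zero$ vanishes identically. Hence the polynomials approximating $\Psi_j-\mathrm{id}$ have coefficients $\lesssim\e^8$.

Expand their composition to order $B$. Each term is an ordered sum of products of at most $B$ of these polynomials and their derivatives. Within a $\Guess$, the sums run over intervals whose ends are polynomials in $(z,z')$. Such sums are again polynomials. We obtain (N4), with coefficients $\lesssim\e^{3/2}$ and with a degree bounded in terms of the constants preceding $k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:renorm}]
At the starting vertex, cover $\R^d$ by the closed Voronoi cells of the points $\zeta\Lambda z$, where $z$ is a site of $\cG_{\ell+1}$ placed in the site coordinates. Use the offset as coordinate in each cell. An edge of $\cN'$ is a segment together with two sites, and its length is that of the segment divided by $t_*$. It is legal if the segment is the run of an edge of $\cG_{\ell+1}$ with these ends.

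To define its cost, take the least cost along the segment between given points of the two cells. Subtract $c_*$ times the new length, and divide by $\kappa\zeta$. Outside the cells the cost is infinite.

Lemmas~\ref{lem:fault} and \ref{lem:cost} give (N1) and the bound for illegal edges. Lemma~\ref{lem:map} gives (N2) and (N4). For (N3), take a minimizing configuration and freeze its interior points. This gives a supergradient, and the proof of Lemma~\ref{lem:orbit} applies. If two paths of $\cN'$ agree on $[-j,j]$, the underlying paths agree for at least $2j+2$ edges on each side of the run. Errors grow along a run by at most $e^{1/\e}$, even after rescaling, since $t_*\lesssim1$. This gives (N5) for $\e/2$.

Take the nominal points of one correct run with zero offset, and replace the last by the first. By Proposition~\ref{prop:gates}(3) and Brouwer's theorem, consecutive points are joined by orbits with $|p|\le\e^9$. This cycle has cost $\lesssim\e$. By Lemma~\ref{lem:fault}, cycles with no clean visit therefore have excess at least $\e$, and do not affect the least mean cost.

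Every other cycle induces a cycle of $\cN'$. The excess of the latter, multiplied by $\kappa\zeta$, is the infimum of the excesses of the cycles inducing it. This proves (1). In (2), the momenta at the clean visits are the unique supergradients of the regular cycle. So every minimizing lift is the orbit with these initial conditions.
\end{proof}

Only Proposition~\ref{prop:gates} is left to prove.

\section{Cancellation of errors}\label{sec:cancel}

This section is algebraic, and all objects are defined over $\Q$. We add to the alphabet finitely many letters called \emph{dials}, whose nominal map is the identity. Let $Z=\{p=0\}$.

A \emph{basic loop} is a word with at most $100$ quadratic shears which either contains no $T$ and has nominal map the identity, or contains one $T$ and has nominal map $\hat T$. A \emph{loop} is obtained by inserting basic loops into a word of point letters whose nominal map is the identity. The nominal map of a loop fixes $Z$ pointwise.

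\subsection{All errors can be detected}
Assign a polynomial vector field $Y_a$ to each letter, and replace $\hat a$ by $(\mathrm{id}+Y_a)\hat a$. To first order, each word $w$ acquires an error $Y_w$. The assignment is \emph{trivial} if $Y_a=X-\hat a_*X$, where $X$ is a polynomial Hamiltonian field plus a multiple of $p\partial_p$.

\begin{lemma}\label{lem:rigid}
If the $Y_a$ are Hamiltonian and $Y_w$ is tangent to $Z$ for every basic loop $w$, then the assignment is trivial.
\end{lemma}
\begin{proof}
Consider the potentials $W=c\cdot x$ and $W=c\cdot x+2x_ix_j$, with $c\in\Z^d$ and $i\ne j$. A polynomial field tangent to the graphs of all these $\nabla W$ is zero. Let $w$ be a word without $T$, with at most $50$ quadratic shears and with nominal map the identity. Insert it between the kicks $W$ and $-W$, and compare with the two kicks alone. We get $Y_w=0$. So the errors respect all such relations, and the dials have no error.

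Choose words for the $2d$ unit translations of $\R^{2d}$. They commute. By the Poincar\'e lemma for finite differences, their errors have the form $X-\hat w_*X$ for one polynomial field $X$. Subtract $X-\hat a_*X$ from each $Y_a$. Then all integer translations have no error.

Consider a word with at most two quadratic shears and an affine nominal map. It conjugates a lattice of integer translations to integer translations, so its error is a constant field. Adding a constant to $X$ removes the error of $-I$. Linear maps commute with $-I$, so their constant errors vanish too.

Let $S$ be a quadratic shear. It conjugates each unit translation to a linear map followed by an integer translation. Hence $\hat S^*Y_S$ is constant. Also $S$ commutes with $\operatorname{diag}(4,2,\dots,2,2^{-d})$, whose cotangent lift fixes no nonzero vector. Thus $Y_S=0$.

For each $W$ as above, the kick $W$ followed by $T$ can be completed to a basic loop by a quadratic kick and an affine point map. So the remaining error of $T$ is zero as well.

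Finally, the original errors were Hamiltonian. Hence the Lie derivative of $dp\wedge dx$ along $X$ is invariant under translations and under $SL_d(\Z)$. It is therefore a multiple of $dp\wedge dx$.
\end{proof}

Fix a complement $E_0$ of the trivial assignments among the Hamiltonian assignments to the original letters. Given $K$, let $\Xi$ be the space of families $\xi=((H_a),\vartheta)$ of polynomials of degree at most $K$ of the following kind. The function $H_a(t,t',x,p)$, given for each letter and dial, vanishes at $x=p=0$. The function $\vartheta(t)$ is taken modulo constants. For every $t$, the fields of the $H_a(t,t,\cdot)$ for the original letters belong to $E_0$. Time shifts $\theta^s$ act unipotently on $\Xi$.

From now on each occurrence of a letter has a positive integer \emph{duration} $s$. It acts by the formal map
\begin{equation}\label{eq:formal}
(\xi,x,p)\mapsto\Big(\theta^s\xi,\ \exp\big(X_{H_a(0,s,\cdot)}+(\vartheta(s)-\vartheta(0))\,p\partial_p\big)\,\hat a(x,p)\Big).
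\end{equation}
Let $\cU$ be the group of $n$-jets at the origin of maps $(\theta^s\xi,\Phi(\xi,x,p))$, where $\Phi$ multiplies $dp\wedge dx$ by $e^{\vartheta(s)-\vartheta(0)}$ and $\Phi(0,x,0)=(x,0)$. It is unipotent, and it contains the loops. Let $G$ be the Zariski closure of the group they generate. We write
\[
\Phi(\xi,x,0)=(x+v,\alpha),\qquad Q(x)=\partial_px'\big|_{\xi=0,\,p=0}.
\]
Our aim is to prescribe $v$ and $\alpha$.

Let $G^j\subset G$ consist of the elements of duration zero which are the identity modulo terms of degree $j$ in $\xi$. The leading term of such an element is a Hamiltonian field. Its Hamiltonian is $-V+p\cdot v+O(p^2)$, where $\alpha=\nabla V$.

\begin{lemma}\label{lem:span}
Every pair of jets $(\nabla V,v)$, homogeneous of degree $j\ge1$ in $\xi$, is the leading term of an element of $G^j$.
\end{lemma}
\begin{proof}
Work first modulo $\xi^2$, without truncating in $x$. Let $\cP$ be the polynomials in $x$ modulo constants. Consider products of loops and their inverses with duration zero and nominal map the identity. Their functions $V$ span a subspace $\mathcal V\subset\Xi^*\otimes\cP$. It is invariant under shifts. It is also invariant under a point word $\phi$, because $\phi w\phi^{-1}=(\phi w\bar\phi)(\phi\bar\phi)^{-1}$, where $\bar\phi$ is the reversed word of inverse letters.

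The module $\cP$ is simple. Indeed, finite differences lead from any nonzero element to a linear one, and shears and linear maps then give all powers of linear forms. Its endomorphisms are scalars, since they preserve the linear forms. Hence $\mathcal V=\Xi'\otimes\cP$ for a shift invariant $\Xi'\subset\Xi^*$.

If $\Xi'\ne\Xi^*$, its annihilator contains some $\xi\ne0$ fixed by the shifts. Let $w$ be a basic loop, and let $\phi$ be a translation or $-I$. Evaluating $\phi w\phi^{-1}w^{-1}$ at $\xi$ gives $V_w\circ\phi=V_w$ in $\cP$. So $V_w=0$, which says that $Y_w$ is tangent to $Z$. This identity is polynomial in the durations, so it holds when some of them are zero. If all are zero, Lemma~\ref{lem:rigid} and the choice of $E_0$ give $H_a(t,t,\cdot)=0$. Now give a single letter the duration $s$, and test it with the kicks $W$ as in that lemma. Its error vanishes. Thus $\xi=0$, a contradiction.

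So every $V$ occurs for $j=1$. For each $i$, a conjugate of $T$, divided by a loop without $T$ of the same duration, gives $k_i\in G$ with duration zero and nominal map $x_i\pe p_i$. The commutator of $k_i$ with an element of $G^j$ has $V=0$ and $v=\pm e_i\partial_iV$. Hence, if all $V$ occur in degree $j$, then all pairs do. Finally, let $f\in\Xi^*$. The commutator with an element of $G^1$ having $V=0$ and $v=fe_1$ turns $V$ into $\pm f\partial_1V$. This gives all $V$ in degree $j+1$.
\end{proof}

\subsection{Cancellation without inverses}

\begin{proposition}\label{prop:cancel}
Let $w_0$ be a word whose $n$-jet is in $\cU$. Let $\phi$ be empty, or a point word for a shear by a monomial of positive degree. Let $\tau_\rho$ be the symplectic map of $x_i\pe\rho$, of $x_i\pe\rho x_j$, or of the kick $\rho x_i$. Let $\Pi\in\Q[\xi]$ vanish at $0$. For every sufficiently divisible $N$ there is a loop $w$ such that, to order $n$, the word $w_0^N\phi^Nw$ has
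\[
\Phi=\Theta\circ\hat\phi^N\circ\tau_{N\Pi(\xi)},\qquad \Theta(\xi,x,0)=(x,0).
\]
Each letter occurs in this word a multiple of three times.
\end{proposition}
\begin{proof}
Order the monomials $\mu$ in $\xi$ by degree, and within a degree so that $\theta^s\mu-\mu$ involves only later monomials. Impose in turn the conditions $\alpha_\mu=0$, $v_\mu=0$ on the coefficients. This defines subgroups $\cU=\cU_1\supset\cU_2\supset\cdots$. When all earlier coefficients vanish, the product of $g$ followed by $g'$ has
\begin{equation}\label{eq:product}
\alpha_\mu+\alpha'_\mu,\qquad v_\mu+v'_\mu+Q'\alpha_\mu
\end{equation}
as its coefficients, and $\alpha_\mu$ is a gradient. So $\cU_{i+1}$ is the kernel of a homomorphism $y_i$ from $\cU_i$ to jets of gradients or of vector fields. We prove by induction that \emph{the values of $y_i$ on loops in $\cU_i$ positively span this space.}

Assume this for all $j<i$. For each such $j$, choose loops $w_{j,1},w_{j,2},\dots$ in $\cU_j$ whose values span and satisfy a relation with positive integer coefficients $c_{j,s}$. Choose linear forms $f_{j,s}$ with $\sum_sf_{j,s}(y)\,y_j(w_{j,s})=-y$. Then
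\begin{equation}\label{eq:correct}
g\mapsto g\prod_sw_{j,s}^{\,f_{j,s}(y_j(g))+t_jc_{j,s}}
\end{equation}
maps $\cU_j$ to $\cU_{j+1}$. It is polynomial in $(g,t_j)$, since the group is unipotent. For $t_j=0$ it is the identity on $\cU_{j+1}$. Composing these maps has two consequences.

(a) \emph{Let $g(N)\in\cU$ be polynomial in $N$, with $g(0)=\mathrm{id}$. For sufficiently divisible $N$ there is a loop $w$ with $g(N)w\in\cU_i$.} Indeed, take for $t_1,t_2,\dots$ successively larger polynomials in $N$ without constant term. All exponents are then positive multiples of $3$. In particular, for a shear $\phi$ as above, $\phi^N$ followed by a loop acts as $\hat\phi^N$ followed by an element of $\cU_i$.

(b) \emph{The loops in $\cU_i$ are Zariski dense in $G\cap\cU_i$.} Indeed, there are loops $w_1,\dots,w_q$ such that $w_1^{m_1}\cdots w_q^{m_q}$, with complex exponents, runs over $G$ (\cite[Proposition 7.5]{Hu}). After \eqref{eq:correct} we have a polynomial map of $(m,t)$ onto $G\cap\cU_i$. Its value is a loop when the parameters are positive and sufficiently divisible, and $m\ll t_1\ll t_2\ll\cdots$. These parameters are Zariski dense.

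Let $\Upsilon$ be a real linear form which is nonnegative on $y_i(w)$ for all loops $w\in\cU_i$. We must show that $\Upsilon=0$.

\textbf{Case 1}: $y_i=\alpha_\mu=\nabla V$. Let $\psi$ be a product of powers $\phi^{\pm N}$ of shears. Enclose $w^m$ between the corrected words for $\psi$ and $\psi^{-1}$ given by (a). This is a loop in $\cU_i$ with potential $mV\circ\psi+O(1)$. Hence $\Upsilon(V\circ\psi)\ge0$.

Suppose $\Upsilon\ne0$, and let $j\ge1$ be the highest degree of $V$ on which it depends. Take for $\psi$ a linear map $A$ followed by $x_1\pe tNx_2^j$, with $t\in\Z$. Then
\[
0\le\Upsilon(V\circ\psi)=\Upsilon(V\circ A)+tN\,\partial_1V(0)\,\Upsilon\big((Ax)_2^j\big).
\]
By (b) and Lemma~\ref{lem:span}, some loop has $\partial_1V(0)\ne0$. So $\Upsilon((Ax)_2^j)=0$. The available $A$ are Zariski dense in $SL_d$, and these powers span the forms of degree $j$. This is a contradiction.

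\textbf{Case 2}: $y_i=v_\mu$. Let $\alpha$ be a rational gradient. By Case 1 there are loops $w_\pm\in\cU_{i-1}$ with $\alpha_\mu=\pm c\alpha$ for some $c>0$. For a loop $w\in\cU_i$, formula \eqref{eq:product} shows that $w_+^mw^{m^2}w_-^m$ lies in $\cU_i$ and has $v_\mu=m^3cQ_w\alpha+O(m^2)$. Both signs of $\alpha$ are allowed, so $\Upsilon(Q_w\alpha)=0$. By (b) this holds for all $w\in G\cap\cU_i$. By Lemma~\ref{lem:span}, each $k_s$ can be corrected by elements of the $G^j$ to lie in that group. Thus $\Upsilon(e_s\partial_sV)=0$ for all $s$ and $V$, and $\Upsilon=0$.

This completes the induction. Apply (a) at the last subgroup, with $g(N)$ the inverse of $\hat\phi^N\tau_{N\Pi}$ followed by $w_0^N\phi^N$.
\end{proof}

\section{Construction of the gates}\label{sec:gates}

We now prove Proposition~\ref{prop:gates}.

\subsection{Normal form and sites}
By (N2), (N4) and interpolation, at each edge the map $\hat a+\cP_a$ is symplectic up to $\lesssim\e^{B/2}$. Take the logarithm of $(\hat a+\cP_a)\hat a^{-1}$ to order $B$, and apply a fixed linear projection onto Hamiltonian fields. On bounded sets we get $\Phi_\omega=\exp(X_{H_a(z,z',\cdot)})\hat a$ up to $\lesssim\e^{B/2}$. The polynomials $H_a$ have coefficients $\lesssim\e$.

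Split the assignment $H_a(z,z,\cdot)$ into a part in $E_0$ and a trivial part, generated by a field $X_z$ polynomial in $z$. Change coordinates at each site $z$ by $\exp X_z$. The trivial part becomes smaller by a factor $\lesssim\e$. Repeat this $B$ times, truncating the Campbell-Hausdorff series. We obtain conformally symplectic charts $\Omega_z$ in which, up to $\lesssim\e^{B/2}$, the letters are
\begin{equation}\label{eq:normal}
\exp\big(X_{H_a(z,z',\cdot)}+(\vartheta(z')-\vartheta(z))\,p\partial_p\big)\,\hat a .
\end{equation}
Here the diagonal assignment lies in $E_0$, the coefficients are $\lesssim\e$, and the degrees are at most some $K_0=K_0(k,B)$. We call \eqref{eq:normal} the \emph{model}.

Number the vertices and the gates of the program by positive integers. For gate $g$ from vertex $i$ to vertex $i'$, define
\[
z_g(s)=L\big((1-s)i+si',0,0,0\big)+Ls(1-s)\big(s^{D_1},s^{D_2},s^{D_3},g\,s^{D_4}\big),\qquad 0\le s\le1,
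\]
where $D_j+2=3(K_0+1)^j$. The word of $g$ will be laid along this curve, with $s$ proportional to time. A suitable $L=\ell^{O(1)}$ makes all its sites integral.

An interior site determines $s$ and $g$, so the paths meet only at the vertices of the program. The restriction of \eqref{eq:normal} to the curve has the form \eqref{eq:formal}. Distinct monomials of degree at most $K_0$ in $z$ restrict to polynomials of distinct degrees. Hence the coefficients of the model are linear functions of the parameters $\xi^0$ of the original letters on any one curve. By Cramer's rule these functions have norm $\ell^{O(1)}$.

\subsection{Dials}
Balanced commutators give $x_1\pe2^{-j}x_2$ by a word of $O(j^2)$ linear letters whose partial products are bounded. So for a dyadic $\sigma$ with $O(\ell)$ digits and $|\sigma|\le\delta^2$, the shear $x_1\pe\sigma x_2$ has such a word of length $\ell^{O(1)}$. We realize a dial by this word, subdividing its time interval with a fixed denominator $\ell^{O(1)}$.

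We count the shear as part of the error of the dial. Up to $\lesssim\e^B$, the dial then has the form \eqref{eq:formal}, with a degree $K$ that does not depend on the number of dials. All parameters $\xi$ are at most $\delta$. The coefficient of $x_2p_1$ in the Hamiltonian of the dial at $t=t'=0$ is a coordinate on $\Xi$. Its value is
\[
\tilde\sigma=\sigma+f_\sigma(\xi^0),
\]
where $f_\sigma$ is a known polynomial with $f_\sigma(0)=0$ and coefficients $\ell^{O(1)}$. Take $B$ dials for each monomial of degree less than $B$ in $\xi^0$, and put
\[
\Pi=\sum_{|\alpha|<B}(\xi^0)^\alpha\prod_{j=1}^B\tilde\sigma_{\alpha,j}.
\]
This polynomial on $\Xi$ does not depend on $\ell$.

Let $\rho(\xi^0)$ be any affine function with rational coefficients $\lesssim\delta^{C_1}$. We claim that the dials can be set so that $N\Pi-\rho\lesssim\e^B$. Proceed by increasing $|\alpha|$. Choose the $\sigma_{\alpha,j}$, of comparable size and all but one powers of $2$, so that the coefficient of $(\xi^0)^\alpha$ is right up to $\e^B$. Each new term of degree less than $B$ contains one of these numbers as a factor. So the dials of order $j$ are $\lesssim\delta^{C_1B^{-j-1}}$. For $C_1\ge3B^B$ they are below $\delta^2$.

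One further dial is a commutator of the kick $x_1$ with a translation by a bounded dyadic number. Its nominal map is the identity, and its nominal cost is an adjustable constant.

\subsection{The words}
Let $w_0$ consist of the kicks $x_i^{n+2}$ for all $i$, the conjugates of $T$ in all coordinate directions, and the adjustable dial. For the kicks we use balanced commutators of shears in three other coordinates, with powers of $x_i$ as coefficients. Their subwords then have degree $O(n)$. These kicks have trivial nominal $n$-jet, so $w_0\in\cU$.

Apply Proposition~\ref{prop:cancel} with a common $N$. For (G1) take the corresponding $\phi$ and $\Pi=0$. For (G2) and the kick gate, take $\phi$ empty and $\Pi$ as above. Only finitely many words arise, and they do not depend on $\ell$. Set the adjustable dial so that the nominal action of the orbit of $0$, with all the dials written out, is at most $\e$ in absolute value. The true action $c_g$ of that orbit is then $\lesssim\e$. By (N5), its dependence on $\omega$ is negligible.

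The restriction of $\Omega_z$ to $Z$ parametrizes the graph of a gradient. At each vertex of the program, use this parametrization as coordinate and subtract the primitive, cutting both off outside a fixed ball. The resulting symplectic chart agrees with $\Omega_z$ on $Z$ near the origin.

In these charts the model of a gate is $\hat\gamma_g$, or the kick, composed on both sides with maps that fix $Z$ pointwise to order $n$ in $(\xi,x)$. Taylor's formula gives (3) for the model, with $Q_g$ read off from its derivative at $0$. The matrix $Q_g$ is close to its nominal value. That value is a sum of nonnegative matrices, and is positive because of $w_0$. The true map differs from the model by $\lesssim\e^{B/2}$. So does its action, up to a constant, by an integration by parts. This proves (3).

\subsection{Lower bounds}
Consider a configuration along a gate with cost less than $P/2$. The word consists of boundedly many point letters, basic loops and kicks $x_i^{n+2}$. We apply the proof of Lemma~\ref{lem:crude} to each block separately. For a basic loop the degree is bounded in terms of $d$, and a dial moves a point by $\lesssim\delta^2R$. The error is thus $\lesssim\delta^2R^{C(d)}$. For a kick it is $O(\e R^{Cn})$. Both tend to zero by the choice of $k_0$, since $n\beta\le3B$.

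Up to a constant, the nominal cost of a basic loop is $0$ or that of $T$. The constants add up to $o(1)$. Therefore
\begin{equation}\label{eq:crude}
H_g(x,x')\ge c\min(1,|x|^{n+2}+|v|^2)-o(1).
\end{equation}
This proves (1) unless $x$ and $x'$ lie in a small fixed ball.

For small $x'$ and $p$, there is a unique small $x$ such that $\Phi_g(x,p)$ lies over $x'$. Let $S(x',p)$ be $p\cdot x$ plus the action of this orbit, so that $\partial_pS=x$. Minimize $p\cdot x+H_g(x,x')$ over $x$, with the linear term cut off outside the unit ball. By \eqref{eq:crude} the minimizing $x$ is small. By Lemma~\ref{lem:orbit} the minimum is $S(x',p)$. Hence
\begin{equation}\label{eq:dual}
H_g(x,x')\ge S(x',p)-p\cdot x .
\end{equation}

Let $x_0$ be the initial point for $p=0$. For $\xi=0$, the orbit of $(x_0,0)$ has action $N\sum_i x_{0,i}^{n+2}+O(|x_0|^{n+3})$ plus a constant. The terms left uncontrolled by Proposition~\ref{prop:cancel} that involve $\xi$ are $O(\delta(|x_0|+\delta)^n)$. Integrating $p'dx'$ and using Young's inequality, we get
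\[
S(x',0)\ge c_g+\kappa_gx_{0,i}+c|x_0|^{n+2}-C\kappa_g^2-o(\e_*),
\]
\[
|x_0-\gamma_g^{-1}(x')|\le C(|x_0|^n+|\kappa_g|+\e_*).
\]
Take $p=c(x_0-x)$ in \eqref{eq:dual}. This adds $c'|x_0-x|^2$ to $S(x',0)$, and (1) follows.

On the bottleneck, (3) gives
\[
S(x',p)=c_g+p\cdot\gamma_g^{-1}(x')-\tfrac12\langle Q_gp,p\rangle+O((|x'|+|p|)|p|^2)+o(\e_*).
\]
Taking $p=Q_g^{-1}v$ proves (2).

\subsection{Calibration and computability}
Up to a negligible error, $\tau$ is the derivative $\partial x_2'/\partial p_2$ at $0$ of the model of the whole bottleneck. Let $\tau'$ be the same derivative in the charts $\Omega_z$. Only the charts at the two ends matter. So $\tau$ is $\tau'$ divided by the conformal factor at the start, plus a term $\lesssim\e$. Similarly, $\kappa$ is $N\Pi$ multiplied by the conformal factor at the start of the kick gate.

The ratio of these two factors is determined by the model. The number $\tau'$ is a sum of positive terms, one for each gate, each of which depends on the model with relative derivatives $\ell^{O(1)}$. Thus, for $\tau\ge1/\e$,
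\[
\kappa\tau=N\Pi\cdot\tau_0\big(1+f(\xi^0)+O(\e^{3/2})\big).
\]
Here $\tau_0\ge c$ is a known rational number, and $f$ is a known linear form of norm $\ell^{O(1)}$ in the parameters on the curve of the kick gate. Neither involves the dials of that gate. Set those dials for $\rho=\e^{60}(1-f)/\tau_0$. This proves (4).

The words of Section~\ref{sec:cancel} are finitely many fixed objects. The polynomial $f_\sigma$ is obtained from a product of $\ell^{O(1)}$ rational matrices of fixed size, which represent the truncated formal maps of the letters. Everything else is obtained by a bounded number of rounds of rational arithmetic, rounding, and sums or matrix products with $\ell^{O(1)}$ terms, on numbers with $\ell^{O(1)}$ digits. Each such operation can be done in space $(\log\ell)^{O(1)}$, and so can a bounded composition of them (\cite[Chapters 15 and 16]{Pa}). This completes the proof of Proposition~\ref{prop:gates}, and with it the proof of Theorem~\ref{thm:main}. \qed

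\end{document}
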